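\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,a4wide,hyperref}

\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\RCD}{{\sf RCD}}
\newcommand{\Test}{{\rm Test}}
\newcommand{\vare}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

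\begin{document}

\title[Second-order structure theory]{Second-Order Structure Theory of Metric-Measure Spaces with Lower Ricci Curvature Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, up to a null set, every $\RCD^*(K,N)$-space is a countable union of pieces of weighted Riemannian manifolds of class $C^2$. At almost every point, the Riemannian distance reproduces the given distance on the ball of radius $r$ with mean error $o(r^3)$. On noncollapsed spaces, and in particular on Alexandrov spaces, the error is $o(r^3)$ uniformly. As a consequence the distance determines a Riemann curvature tensor almost everywhere, and the Bakry-\'Emery inequality holds pointwise. Examples show that $C^2$ cannot be improved to $C^{2,\alpha}$, and that the uniform estimate can fail at every point of a collapsed space.
\end{abstract}

\maketitle
\tableofcontents

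\section{Introduction}

Cheeger and Colding \cite{CC} proved that limits of manifolds with a lower Ricci bound are rectifiable. Mondino and Naber \cite{MN} obtained the same conclusion for every $\RCD^*(K,N)$-space: almost all of the space is covered by countably many sets which are $(1+\vare)$-biLipschitz to subsets of euclidean spaces, and almost every point has a unique, euclidean, tangent cone. It was later shown that the measure is absolutely continuous in these charts \cite{DMR,GP1,KM}, that the charts all have the same dimension $n$, called the essential dimension \cite{BS}, and that they can be taken harmonic \cite{BPS}. More is known for \emph{noncollapsed} spaces, those with $\mm=\HH^N$ and hence $n=N$. They are uniformly rectifiable \cite{HVV}, and a recent preprint \cite{OAI} constructs biLipschitz charts on open neighborhoods of their regular points.

These results do not differentiate the Riemannian metric. One derivative is available in several forms. On Alexandrov spaces the metric is $BV$ in Perelman's DC coordinates \cite{Per}, following Otsu and Shioya \cite{OS}. A Levi-Civita connection was constructed by Honda \cite{Hon} on Ricci limits and by Gigli \cite{Gig} on $\RCD$ spaces. The work closest to ours is that of Bru\`e, Mondino and Semola \cite{BMS}. They correct harmonic coordinates by quadratic polynomials, and show that $\HH^N(B_r(x))/\omega_Nr^N=1+o(r)$ at almost every point of a noncollapsed space.

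Curvature requires two derivatives of the metric, and it enters distances at order $r^3$. In dimension three and higher, the full curvature tensor has been defined as a distribution on $\RCD$ spaces \cite{GigRm}, and as a measure on smoothable Alexandrov spaces \cite{LP}. The purpose of this paper is to show that the second derivative exists almost everywhere, under exactly the hypotheses of \cite{MN}.

\begin{theorem}[Second-order rectifiability of $\RCD^*(K,N)$-spaces]\label{t:main}
Let $(X,\sfd,\mm)$ be an $\RCD^*(K,N)$-space of essential dimension $n$, with $1<N<\infty$, and let $\vare>0$. Up to an $\mm$-null set, $X$ is a countable union of compact sets $E$ with the following property. There are a Lipschitz map $u:X\to\R^n$, harmonic near $E$ and $(1+\vare)$-biLipschitz on $E$, a Riemannian metric $g$ of class $C^2$ on $\R^n$, and a function $V\in C^2(\R^n)$ such that:
\begin{enumerate}
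\item $u_\sharp(\mm\llcorner E)=e^{-V}\vol_g\llcorner u(E)$.
\item Setting $D(y,z):=|\sfd(y,z)-\sfd_g(u(y),u(z))|$, at every $x\in E$ we have, as $r\downarrow0$,
\begin{equation}\label{e:main}
\fint_{B_r(x)}D(x,z)\,d\mm(z)+\fint_{B_r(x)}\fint_{B_r(x)}D(y,z)\,d\mm(y)\,d\mm(z)=o(r^3).
\end{equation}
\item If $X$ is noncollapsed, then $\sup_{y,z\in B_r(x)}D(y,z)=o(r^3)$ at every $x\in E$.
\item A locally bounded function with measure-valued Laplacian agrees on $E$, outside a set of arbitrarily small measure, with $F\circ u$ for some $F\in C^2(\R^n)$. For a test function, and in particular for a component of any other of the maps $u$, one can take $F\in C^3(\R^n)$.
\end{enumerate}
\end{theorem}

The points $y,z$ in (2) and (3) range over the whole ball, not just over $E$. Finite dimensional Alexandrov spaces are noncollapsed $\RCD$ spaces \cite{Pet,ZZ}, so (3) applies to them. To our knowledge the theorem is new also for Ricci limits and for Alexandrov spaces of dimension at least three.

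\begin{remark}
The Appendix gives two examples. In the first, $g$ cannot be chosen of class $C^{2,\alpha}$ for any $\alpha>0$. The second is a collapsed space in which the conclusion of (3) fails at every point, for every choice of $u$ and $g$.
\end{remark}

The precision of \eqref{e:main} is exactly what is needed to make the curvature of $g$ an invariant of $X$.

\begin{corollary}[$\mm$-a.e. existence of the curvature tensor]\label{c:curv}
For $\mm$-a.e. $x$, the tensor $\Rm(x):=\Rm_g(u(x))$ does not depend on the choice of $(E,u,g)$, in the sense of Proposition \ref{p:unique}. Almost everywhere on $u(E)$,
\begin{equation}\label{e:BE}
\Ric_g+\Hess_gV-\frac{dV\otimes dV}{N-n}\ge Kg,
\end{equation}
where for $N=n$ we have $dV=0$ and the fraction is omitted. If $X$ is noncollapsed, then for $\mm$-a.e. $x$
\begin{equation}\label{e:vol}
\frac{\HH^n(B_r(x))}{\omega_nr^n}=1-\frac{{\rm Scal}(x)}{6(n+2)}\,r^2+o(r^2).
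\end{equation}
\end{corollary}

This tensor does not see curvature carried by null sets, so it is not the measure-valued tensor asked for in \cite{LP}. We also obtain a power rate in the uniqueness of tangent cones. Here and below $\BB_r(a)$ is a ball in $\R^n$, and $\BB_r:=\BB_r(0)$.

\begin{corollary}[Rate of convergence to the tangent cone]\label{c:rate}
For $\mm$-a.e. $x$ we have $\sfd_{GH}(B_r(x),\BB_r)=o(r^{1+2/(2N+1)})$. If $X$ is noncollapsed, then $\sfd_{GH}(B_r(x),\BB_r)=O(r^3)$ for $\mm$-a.e. $x$.
\end{corollary}

\subsection{Outline of Paper and Proof}

In harmonic coordinates the Ricci tensor is an elliptic operator on the metric \cite{DK}. On an $\RCD^*(K,N)$-space, what remains of this fact is that the Gram matrix $G^{ij}=\langle\nabla u^i,\nabla u^j\rangle$ has a measure-valued Laplacian. On $\R^n$, such functions have a second-order expansion in $L^1$ at almost every point \cite{CZ,ABC}.

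After recalling the known theory in Section \ref{s:prel}, we prove the corresponding statement on $X$ in Section \ref{s:jets}. Singular integrals are replaced by a variational truncation of the Laplacian. This is a form of the obstacle decomposition, or partial balayage, recently applied to Riesz transforms by Ouyang, Spector and Stockdale \cite{OSS}. In Section \ref{s:metric} we use the equation $\Delta u=0$ to expand the measure to the same order. Whitney's extension theorem then produces $g$ and $V$.

Section \ref{s:dist} passes from the Gram matrix to distances. The lower bound for $\sfd$ holds for all pairs of points, because $G$ is almost subharmonic. The upper bound in the mean comes from an integration by parts. The uniform upper bound is harder, since we must control the error in $G$ along one given curve. In the noncollapsed case we show that the Laplacian of this error satisfies an approximate contracted Bianchi identity. Together with positivity, this yields a monotonicity formula which bounds the required line integral. The main results are assembled in Section \ref{s:main}.

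\section{Preliminaries and notation}\label{s:prel}

Throughout, $(X,\sfd,\mm)$ is an $\RCD^*(K,N)$-space, not reduced to a point, and $\mm$ has full support. This condition is equivalent to $\RCD(K,N)$ \cite{CM,Li}. Integrals over subsets of $X$ are taken with respect to $\mm$ unless indicated, and repeated indices are summed. Constants $C,c$ may depend on $X$, on the chart and on the base point, but not on the radius.

\subsection{Calculus}

Put $\Gamma(f,f'):=\langle\nabla f,\nabla f'\rangle$ and $\Gamma(f):=\Gamma(f,f)$. We write $\Delta^\star f=\mu$ if $f\in W^{1,2}_{loc}$ and $\mu$ is a Radon measure with $-\int\Gamma(f,\varphi)=\int\varphi\,d\mu$ for all compactly supported Lipschitz $\varphi$. We use the following known facts.

\smallskip
\noindent{\bf (P1)} For $s\le r\le1$ we have $\mm(B_s(y))\ge c(s/r)^N\mm(B_r(y))$. There is $p\in(1,2]$ such that
$$\Big(\fint_{B_r}|f-f_{B_r}|^p\Big)^{1/p}\le Cr\fint_{B_{2r}}|\nabla f|,$$
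where $f_{B_r}$ is the mean value \cite{Raj,BB}. Summing over dyadic radii gives, for $k\ge0$,
\begin{equation}\label{e:tele}
\fint_{B_r(x)}|\nabla f|=o(r^k)\quad\Longrightarrow\quad\fint_{B_r(x)}|f-c_0|=o(r^{k+1})\ \text{ for some }c_0\in\R.
\end{equation}

\noindent{\bf (P2)} If $w$ is bounded and $\Delta^\star w\ge-\Lambda\mm$ on $B_{2s}(y)$, with $s\le1$ and $\Lambda\geq0$, then, after decreasing $p>1$ if necessary,
$$\operatorname*{ess\,sup}_{B_s(y)}w_++\Big(\fint_{B_s(y)}|w|^p\Big)^{1/p}\le C\Big(\fint_{B_{2s}(y)}|w|+\Lambda s^2\Big).$$
This is Moser's local bound for subsolutions, followed by the weak Harnack inequality for $\sup w-w$; see \cite[Chapter 8]{BB}.

\smallskip
\noindent{\bf (P3)} For $t\le1$ the heat flow satisfies ${\rm Lip}(H_tf)\le Ct^{-1/2}\|f\|_\infty$. A Lipschitz function with $|\nabla f|\le L$ a.e. on an open set is locally $L$-Lipschitz there \cite{AGS}. For $r\le1$ there are \emph{good cut-off functions} $0\le\chi\le1$, equal to $1$ on $B_r(x)$ and supported in $B_{2r}(x)$, with $r|\nabla\chi|+r^2|\Delta\chi|\le C$ \cite[Lemma 3.1]{MN}.

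\smallskip
\noindent{\bf (P4)} The class $\Test$ of \emph{test functions}, those $f\in D(\Delta)$ with $f,|\nabla f|,\Delta f\in L^\infty$ and $\Delta f\in W^{1,2}$, is an algebra. If $f\in D(\Delta)$ is Lipschitz and $f'\in\Test$, then $\Gamma(f,f')\in W^{1,2}$. If $f,f'\in\Test$, then $\Gamma(f,f')$ has a measure-valued Laplacian, and
\begin{equation}\label{e:bochner}
\tfrac12\Delta^\star\Gamma(f)\ge\big(\Gamma(f,\Delta f)+K\Gamma(f)+\tfrac1N(\Delta f)^2\big)\mm;
\end{equation}
see \cite{Sav,EKS,Gig}. A Lipschitz harmonic function on a ball agrees with a test function on any smaller concentric ball \cite{BPS}.

\subsection{First-order structure}

For a map $u=(u^1,\dots,u^n)$ we always write $G:=(\Gamma(u^i,u^j))_{ij}$.

\smallskip
\noindent{\bf (P5)} Almost every $x$ is \emph{regular}. By this we mean that $\R^n$ is the only tangent cone at $x$, and that $\theta(x):=\lim_{r\downarrow0}\mm(B_r(x))/\omega_nr^n$ exists in $(0,\infty)$. On the regular set $\mm=\theta\HH^n$ \cite{MN,BS,AHT}. The tangent module has dimension $n$ \cite{GP2}, so the $\nabla u^i$ span it on $\{\det G>0\}$. The essential dimension is lower semicontinuous under pointed measured Gromov-Hausdorff convergence \cite{Kit}.

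\smallskip
\noindent{\bf (P6)} Given $\eta>0$, every sufficiently small ball around a regular point carries a Lipschitz harmonic map to $\R^n$ with $\fint|G-I|\le\eta$ \cite{BPS}.

\smallskip
\noindent{\bf (P7)} Let $X$ be noncollapsed, let $u$ be harmonic near a regular point $x$, and suppose $\fint_{B_r(x)}|G-I|\to0$. By the canonical Reifenberg theorem \cite{CJN,BNS,HP}, $u$ maps a neighborhood of $x$ homeomorphically onto an open subset of $\R^n$. On this neighborhood the area formula reads $u_\sharp(\sqrt{\det G}\,\mm)=\LL^n$.

\subsection{Harmonic charts}

The material in this subsection is essentially known, cf. \cite{MN,BPS}. We give it in the form that we need.

\begin{lemma}\label{l:split}
For $L,\eta>0$ there is $\delta=\delta(L,\eta)\in(0,\eta)$ with the following property. Let $s\le\delta$, let $u:B_{s/\delta}(y)\to\R^n$ be harmonic and $L$-Lipschitz, and suppose that $\fint_{B_t(y)}|G-I|\le\delta$ for all $t\in[s,s/\delta]$. Then
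$$\big||u(z)-u(y)|-s\big|\le\eta s\ \text{ whenever }\sfd(y,z)=s,\qquad \mm(B_{s/2}(y))\le2^{1/4-n}\mm(B_s(y)).$$
\end{lemma}

\begin{proof}
Take counterexamples with $\delta\to0$, rescale so that $s=1$, and subtract $u(y)$ from $u$. A subsequence converges to an $\RCD(0,N)$-space $Y$ with a Lipschitz map $v:Y\to\R^n$. By \cite{AH} the convergence is locally strong in $W^{1,2}$ and $v$ is harmonic, so $\Gamma(v^i,v^j)=\delta^{ij}$. Hence $Y$ splits off $\R^n$ \cite[Lemma 1.21]{ABS}. By (P5) the other factor is a point. Thus $v$ is a Lipschitz harmonic map on $\R^n$ with orthonormal gradients, and so it is an isometry. Both conclusions therefore hold far enough along the sequence, a contradiction.
\end{proof}

We may assume $\vare\le1/10$.

\begin{definition}
A \emph{chart} $(u,U,E)$ consists of an open ball $U$, a compact set $E\subset U$, and a map $u\in\Test^n$ which is harmonic on $U$. We require that every $x\in E$ is regular, is a Lebesgue point of $G$ with $|G(x)-I|\le\vare$, and satisfies
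\begin{equation}\label{e:chart}
(1+\vare)^{-1}\sfd(x,y)\le|u(x)-u(y)|\le(1+\vare)\sfd(x,y)\qquad\text{for all }y\in U.
\end{equation}
We put $\nu:=u_\sharp(\mm\llcorner U)$. To \emph{normalize at} $x\in E$ is to replace $u$ by $G(x)^{-1/2}(u-u(x))$.
\end{definition}

After normalization, $\sfd(x,\cdot)/2\le|u|\le2\sfd(x,\cdot)$ on $U$. If $\psi$ is supported near $0$, we regard $\psi\circ u$ as a function with compact support in $U$. Harmonicity then gives, for smooth vector fields $Y$ supported near $0$,
\begin{equation}\label{e:gauge}
\int_UG^{ij}\,\partial_iY_j(u)=0.
\end{equation}

\begin{lemma}\label{l:charts}
There are countably many charts whose sets $E$ cover almost all of $X$. If a chart is normalized at $x\in E$, the measures $\nu_r(A):=r^{-n}\nu(rA)$ converge weakly to $\theta(x)\LL^n$ as $r\downarrow0$.
\end{lemma}

\begin{proof}
Apply (P6) at a density point of a given set of positive measure. We find $u\in\Test^n$ which is harmonic on a ball, and has $\det G>0$ on a subset of positive measure of the given set in that ball. By exhaustion there is a countable family of maps $u$ such that, for a.e. $x$, one of them is harmonic near $x$ and $x$ is a Lebesgue point of $G$ with $\det G(x)>0$.

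Compose with rational matrices approaching $G(x)^{-1/2}$. The Lipschitz constants stay below an integer $L$, and eventually $\fint_{B_t(x)}|G-I|\le\delta(L,\vare/2)$ for all $t\le1/j$ and some integer $j$. Lemma \ref{l:split} gives \eqref{e:chart} for $\sfd(x,y)\le\delta/j$. It remains to sort the points according to $u,L,j$, intersect with small balls, and use inner regularity.

For the second statement, Lemma \ref{l:split} gives $|u(y)|/\sfd(x,y)\to1$ as $y\to x$. Hence $\nu_r(\BB_t)\to\theta(x)\omega_nt^n$ for each $t$. By \eqref{e:gauge} and $\fint_{B_r(x)}|G-I|\to0$, every weak limit of $\nu_r$ has zero distributional gradient.
\end{proof}

\section{Taylor expansion of functions with measure-valued Laplacian}\label{s:jets}

Fix a chart $(u,U,E)$. We say that $f$ has a \emph{$k$-jet} at $x\in E$ if there is a polynomial $Q$ of degree at most $k$ with
$$\fint_{B_r(x)}|f-Q\circ u|=o(r^k).$$
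This notion is unaffected by normalization. Our aim is Theorem \ref{t:jets}.

\subsection{Truncation of the Laplacian}

\begin{lemma}\label{l:trunc}
Let $f\in W^{1,2}\cap L^\infty$ have compact support, and let $\Delta^\star f=\mu$. For every $\lambda>0$ there is a bounded Lipschitz function $f_\lambda\in W^{1,2}$ with
$$|\Delta^\star f_\lambda|\le\lambda\mm,\qquad\mm(\{f_\lambda\ne f\})\le|\mu|(X)/\lambda.$$
\end{lemma}

\begin{proof}
Minimize $\frac12\int\Gamma(v)+\lambda\int|f-v|$ over $v\in W^{1,2}\cap L^1$. Truncating $v$ at $\pm\|f\|_\infty$ does not increase this functional. So there is a minimizing sequence which is bounded in $L^1\cap L^\infty$, and hence in $W^{1,2}$. By convexity and lower semicontinuity there is a bounded minimizer $f_\lambda$.

Minimality gives $|\int\Gamma(f_\lambda,\varphi)|\le\lambda\|\varphi\|_1$ for $\varphi\in W^{1,2}\cap L^1$. Thus $\Delta^\star f_\lambda=q\mm$ with $|q|\le\lambda$. The formula $f_\lambda=H_1f_\lambda-\int_0^1H_tq\,dt$ and (P3) show that $f_\lambda$ is Lipschitz.

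Let $w:=f-f_\lambda$, and let $w_\tau$ be its truncation at $\pm\tau$. For $0<t<1$ we have $|w-tw_\tau|=|w|-t|w_\tau|$. Comparing $f_\lambda$ with $f_\lambda+tw_\tau$ and letting $t\downarrow0$, we get
$$\lambda\int|w_\tau|\le\int\Gamma(f_\lambda,w_\tau)\le\int\Gamma(f,w_\tau)\le\tau|\mu|(X).$$
The last inequality holds because $w_\tau$ is a $W^{1,2}$-limit of compactly supported Lipschitz functions bounded by $\tau$. Divide by $\tau$ and let $\tau\downarrow0$.
\end{proof}

The next lemma shows that the remainder $f-f_\lambda$ does not affect second-order expansions.

\begin{lemma}\label{l:flat}
Let $\Delta^\star w=\mu$. At $\mm$-a.e. $x\in\{w=0\}$ we have $\fint_{B_r(x)}|w|=o(r^2)$, and the density of the absolutely continuous part of $\mu$ vanishes.
\end{lemma}

\begin{proof}
Almost every $x\in\{w=0\}$ is a density point of this set and satisfies $|\mu|(B_r)\le M\mm(B_r)$ for some $M$ and all small $r$, where $B_r=B_r(x)$. Fix such a point and $\tau\in(0,1)$. Put
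$$t:=\tau r^2,\qquad a:={\rm sgn}(w)1_{B_r},\qquad\varphi:=\int_0^tH_sa\,ds.$$
Then $|\varphi|\le t$, ${\rm Lip}(\varphi)\le C\sqrt t$ and $\Delta\varphi=H_ta-a$. The function $H_ta$ is $C/(\sqrt\tau r)$-Lipschitz, and $\|H_ta\|_1\le\|a\|_1=o(\mm(B_r))$. By doubling, $\sup_{B_{2r}}|H_ta|\to0$ as $r\downarrow0$.

For a good cut-off function $\chi$ we have $\int w\Delta(\chi\varphi)=\int\chi\varphi\,d\mu$, and
$$\Delta(\chi\varphi)=-a+\chi H_ta+2\Gamma(\chi,\varphi)+\varphi\Delta\chi.$$
Therefore
$$\int_{B_r}|w|\le\tau r^2|\mu|(B_{2r})+(C\sqrt\tau+o(1))\int_{B_{2r}}|w|.$$
So $q(r):=r^{-2}\fint_{B_r}|w|$ satisfies $q(r)\le CM\tau+C\sqrt\tau\,q(2r)$ for all small $r$, with $C$ independent of $\tau$. If $C\sqrt\tau\le1/2$, iteration gives $\limsup_{r\downarrow0}q(r)\le2CM\tau$. Since $\tau$ is arbitrary, $q(r)\to0$.

Finally $\int\chi\,d\mu=\int w\Delta\chi=o(\mm(B_r))$. The second assertion follows by differentiation of measures.
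\end{proof}

\subsection{Integration of jets}

\begin{lemma}\label{l:integrate}
Let $f$ be Lipschitz and $k\in\{1,2\}$. If all the functions $G^{ij}$ and $\Gamma(f,u^j)$ have $k$-jets at $x\in E$, then $f$ has a $(k+1)$-jet at $x$.
\end{lemma}

\begin{proof}
Normalize at $x$. Let $P^{ij}$ and $b^j$ be the given jets, so that $P(0)=I$. Let $Q=(Q_i)$ be the Taylor polynomial of degree $k$ of $P^{-1}b$, and put $\xi:=\nabla f-Q_i(u)\nabla u^i$. Then $\xi$ is bounded and $\fint_{B_r}|\langle\xi,\nabla u^j\rangle|=o(r^k)$. Where $G\ge I/2$ we have $|\xi|\le C\sum_j|\langle\xi,\nabla u^j\rangle|$, by (P5). By Chebyshev's inequality the rest of $B_r$ has relative measure $o(r^k)$. Hence
$$\fint_{B_r}|\nabla f-Q_i(u)\nabla u^i|=o(r^k).$$
If the form $Q_i\,da^i$ is closed, it is the differential of a polynomial, and \eqref{e:tele} finishes the proof.

Suppose it is not closed. Let $Q'$ be its first homogeneous part which is not closed, and let $l\le k$ be the degree of $Q'$. Subtracting a polynomial in $u$ from $f$ removes the lower parts. Then $\fint_{B_r}|\nabla f-Q'_i(u)\nabla u^i|=o(r^l)$, and (P1) gives $(\fint_{B_{2r}}|f-f_{B_{2r}}|^p)^{1/p}=O(r^{l+1})$. For $\psi\in C_c^\infty(\BB_1)$ and fixed $i,j$, consider
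$$Z:=\partial_j\psi(u/r)\nabla u^i-\partial_i\psi(u/r)\nabla u^j.$$
Since $u$ is harmonic and $D^2\psi$ is symmetric, $|\dv Z|\le Cr^{-1}|G-I|$. As $G$ is bounded, every power of $|G-I|$ has mean $o(1)$ on $B_{2r}$. H\"older's inequality now gives
$$\int\langle\nabla f,Z\rangle=-\int(f-f_{B_{2r}})\dv Z=o(r^{n+l}).$$
Divide by $r^{n+l}$ and use Lemma \ref{l:charts}. We obtain $\int_{\R^n}(Q'_i\partial_j\psi-Q'_j\partial_i\psi)\,da=0$ for all $\psi,i,j$. So $Q'$ is closed, a contradiction.
\end{proof}

\begin{theorem}[Existence of jets]\label{t:jets}
A function $f$ has, at $\mm$-a.e. point of $E$:
\begin{enumerate}
\item a $1$-jet, if $f\in W^{1,2}_{loc}$;
\item a $2$-jet, if $f$ is locally bounded and has a measure-valued Laplacian;
\item a $3$-jet, if $f\in\Test$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $x\in E$ be a Lebesgue point of the Gram matrix of $f,u^1,\dots,u^n$ at which this matrix has rank $n$. By (P5), almost every point of $E$ is of this kind. There is then $\ell\in\R^n$ with $\fint_{B_r(x)}\Gamma(f-\ell\cdot u)\to0$, and \eqref{e:tele} applies.

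(2) Multiplying by a good cut-off function, we may assume that $f$ has compact support. Take $f_\lambda$ from Lemma \ref{l:trunc}. By (P4), applied after a cut-off, $\Gamma(f_\lambda,u^j)$ and $G^{ij}$ belong to $W^{1,2}_{loc}$. By (1) and Lemma \ref{l:integrate}, $f_\lambda$ has a $2$-jet a.e. on $E$. By Lemma \ref{l:flat}, this is also a $2$-jet of $f$ at a.e. point of $E\cap\{f=f_\lambda\}$. Let $\lambda\to\infty$.

(3) By (P4) and (2), the functions $\Gamma(f,u^j)$ and $G^{ij}$ have $2$-jets a.e. Apply Lemma \ref{l:integrate} again.
\end{proof}

\section{Construction of the metric and the weight}\label{s:metric}

By (P4) and Theorem \ref{t:jets}, $G$ has a $2$-jet $P_x$ at a.e. $x\in E$. We now show that this forces a weak expansion of $\nu$ to the same order. For a signed measure $\mu$ on $\R^n$ put
$$\|\mu\|_{b,r}:=r^{-n}\sup\Big\{\int\psi\Big(\frac{a-b}r\Big)\,d\mu(a):\ \psi\in C_c^\infty(\BB_1),\ |\nabla\psi|\le1\Big\}.$$

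\begin{proposition}[Expansion of the measure]\label{p:measure}
Suppose $G$ has a $2$-jet $P_x$ at $x\in E$. Then there is a polynomial $\Theta_x$ of degree at most two, positive at $u(x)$, such that
\begin{equation}\label{e:theta}
\|\nu-\Theta_x\LL^n\|_{u(x),r}=o(r^2),\qquad\partial_i(\Theta_xP_x^{ij})(a)=O(|a-u(x)|^2).
\end{equation}
\end{proposition}

\begin{proof}
Normalize at $x$, write $P=P_x$, and put $A:=-P^{-1}\dv P$. Take $Y=P^{-1}\Psi$ in \eqref{e:gauge} and replace $G$ by $P(u)$. Uniformly in $\Psi\in C_c^\infty(\BB_r;\R^n)$ we obtain
\begin{equation}\label{e:weak}
\int(\dv\Psi+A\cdot\Psi)\,d\nu=o(r^{n+2})\|D\Psi\|_\infty.
\end{equation}
If $W$ is smooth, testing with $e^{-W}\Psi$ shows that \eqref{e:weak} also holds with $e^{-W}\nu$ and $A-\nabla W$ in place of $\nu$ and $A$.

First take $W(a)=A(0)\cdot a$, and test with $\Psi=\Psi_0(\cdot/r)$, where $\Psi_0=\partial_j\psi\,e_i-\partial_i\psi\,e_j$ is divergence free. Divide by $r^{n+1}$ and use Lemma \ref{l:charts}. This gives $\int(DA(0)a)\cdot\Psi_0\,da=0$ for all $\psi\in C_c^\infty(\BB_1)$, so $DA(0)$ is symmetric.

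We can therefore choose a quadratic $W$ with $W(0)=0$ and $A-\nabla W=O(|a|^2)$. Since $\|\Psi\|_\infty\le r\|D\Psi\|_\infty$, the measure $\tilde\nu:=e^{-W}\nu$ satisfies $\int\dv\Psi\,d\tilde\nu=o(r^{n+2})\|D\Psi\|_\infty$. Uniformly over the functions $\psi$ in the definition of $\|\cdot\|_{0,r}$, it follows that
$$\frac d{ds}\Big(s^{-n}\int\psi\Big(\frac as\Big)d\tilde\nu\Big)=-s^{-n}\int\dv\Big(\frac as\,\psi\Big(\frac as\Big)\Big)d\tilde\nu=o(s).$$
Integrating over $(0,r)$ and using Lemma \ref{l:charts}, we get $\|\tilde\nu-\theta(x)\LL^n\|_{0,r}=o(r^2)$. Multiplication by $e^W$ preserves this estimate. Let $\Theta_x$ be the second Taylor polynomial of $\theta(x)e^W$. The second estimate in \eqref{e:theta} follows from $\dv(e^WP)=e^WP(\nabla W-A)$.
\end{proof}

\begin{proposition}[Extension of the jets]\label{p:whitney}
Let $f$ have a $k$-jet $Q_x$ at a.e. $x\in E$. There are compact sets $E'\subset E$, with $\mm(E\setminus E')$ arbitrarily small, and functions $F\in C^k(\R^n)$ whose Taylor polynomial at $u(x)$ is $Q_x$ for all $x\in E'$. The same holds for the polynomials $\Theta_x$, with $k=2$.
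\end{proposition}

\begin{proof}
Polynomials $Q$ of degree at most $k$ form a finite dimensional space. By Lemma \ref{l:charts}, for $r\le r_x$ they all satisfy
$$\sup_{\BB_r(u(x))}|Q|\le C_x\fint_{B_r(x)}|Q\circ u|.$$
It follows that $Q_x$ is the limit, as $r\downarrow0$, of the least-squares approximations of $f$ on $B_r(x)$ by such polynomials in $u$. In particular it depends measurably on $x$.

By Egorov's theorem, choose $E'$ on which $C_x$ and $1/r_x$ are bounded and the $o(r^k)$ in the definition of a jet is uniform. For $x,y\in E'$ and small $r=\sfd(x,y)$ we then have, uniformly,
$$\sup_{\BB_r(u(x))}|Q_x-Q_y|\le C\fint_{B_r(x)}|f-Q_x\circ u|+C\fint_{B_{2r}(y)}|f-Q_y\circ u|=o(r^k).$$
Hence $D^\alpha(Q_x-Q_y)(u(x))=o(|u(x)-u(y)|^{k-|\alpha|})$ for $|\alpha|\le k$. This is the hypothesis of Whitney's extension theorem.

The derivatives of $\Theta_x$ at $u(x)$ are limits of derivatives of mollifications of $\nu$, so they too are measurable in $x$. For $r=|u(x)-u(y)|$, the equivalence of norms on polynomials gives
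$$\sup_{\BB_r(u(x))}|\Theta_x-\Theta_y|\le C\|\nu-\Theta_x\LL^n\|_{u(x),r}+C\|\nu-\Theta_y\LL^n\|_{u(y),2r},$$
and we conclude in the same way.
\end{proof}

We now replace $E$ by countably many compact subsets which exhaust it in measure. On each of them, still called $E$, the polynomials $P_x^{ij}$ and $\Theta_x$ are the Taylor polynomials at $u(x)$ of $C^2$ functions $g^{ij}$ and $\Theta$. After a modification outside a neighborhood of $u(E)$, the matrix $(g^{ij})$ is positive definite and $\Theta>0$. Define
\begin{equation}\label{e:gV}
g:=(g^{ij})^{-1},\qquad e^{-V}\sqrt{\det g}:=\Theta.
\end{equation}
By \eqref{e:chart}, $u_\sharp(\mm\llcorner E)=\nu\llcorner u(E)$. By \eqref{e:theta}, $\nu$ has the finite density $\Theta$ at every point of $u(E)$. Therefore
\begin{equation}\label{e:onE}
u_\sharp(\mm\llcorner E)=e^{-V}\vol_g\llcorner u(E),\qquad G^{ij}=g^{ij}\circ u\ \text{ on }E,\qquad\partial_i(\Theta g^{ij})=0\ \text{ on }u(E).
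\end{equation}

\section{Estimates on the distance}\label{s:dist}

Fix $x\in E$ and normalize at $x$. Write $P=P_x$, and let $\bar\sfd$ be the distance of the smooth metric $\bar g:=P^{-1}$ near $0$. Since $g-\bar g=o(|a|^2)$,
\begin{equation}\label{e:gbar}
\sup_{\BB_r\times\BB_r}|\sfd_g-\bar\sfd|=o(r^3).
\end{equation}
So it is enough to compare $\sfd$ with $\bar\sfd$. The error is governed by the bounded symmetric matrix
$$h:=P\circ u-G.$$
By the definition of $P$, by \eqref{e:bochner} and by the chain rule, there is a constant $\Lambda$ such that
\begin{equation}\label{e:h}
\fint_{B_r(x)}|h|=o(r^2),\qquad\Delta^\star h\le\Lambda I\,\mm\ \text{ near }x.
\end{equation}
Inequalities between matrices are meant as quadratic forms. In this section $\delta:=\delta({\rm Lip}(u),1/10)$ is the constant of Lemma \ref{l:split}.

\subsection{The lower bound}

We use subharmonicity in the same way as in the sharp gradient bound for splitting maps of Cheeger and Naber \cite{CN}.

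\begin{proposition}\label{p:lower}
We have $h\ge-o(r^2)I$ a.e. on $B_r(x)$. Moreover $\bar\sfd(u(y),u(z))\le(1+o(r^2))\,\sfd(y,z)$ uniformly for $y,z\in B_r(x)$.
\end{proposition}

\begin{proof}
Fix $\sigma\in(0,1)$. For a unit vector $v$, apply (P2) to $-h(v,v)$ on balls of radius $\sigma r$ centered in $B_r(x)$. By (P1) and \eqref{e:h} we get $-h(v,v)\le C\sigma^{-N}o(r^2)+C\Lambda\sigma^2r^2$. Since $\sigma$ is arbitrary, the first assertion follows.

Let $f:=\bar\sfd(u(y),u(\cdot))$. For $\tau>0$, $(f^2+\tau)^{1/2}$ is the composition of $u$ with a smooth function whose $\bar g$-gradient has norm at most $1$. By the first assertion its gradient has norm at most $1+o(r^2)$ a.e. on $B_{4r}(x)$. Apply (P3) along a geodesic from $y$ to $z$, and let $\tau\downarrow0$.
\end{proof}

\subsection{The upper bound in the mean}

As in \cite{BMS}, we use a function of the harmonic coordinates as an approximate squared distance.

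\begin{proposition}\label{p:mean}
Let $w_y(z):=\big(\sfd(y,z)-\bar\sfd(u(y),u(z))\big)_+$. Then
$$\fint_{B_r(x)}w_x+\fint_{B_r(x)}\Big(\fint_{B_r(x)}w_y\Big)d\mm(y)=o(r^3).$$
\end{proposition}

\begin{proof}
Let $S$ be the set of $y\in B_r(x)$ with $\fint_{B_t(y)}|h|\le\delta/2$ for all $t\le20r/\delta$. For small $r$ we have $x\in S$, and the maximal inequality gives $\mm(B_r(x)\setminus S)=o(r^{n+2})$. Since $w_y\le2r$ on $B_r(x)$, the points $y\notin S$ contribute $o(r^3)$.

Fix $y\in S$, and put $\rho:=\sfd(y,\cdot)$, $f:=\bar\sfd(u(y),u(\cdot))$ and $w:=w_y$. Lemma \ref{l:split} applies at $y$ at all scales up to $20r$. Hence $\rho/2\le f\le2\rho$ and $0\le w\le f$ on $B_{20r}(y)$, and
\begin{equation}\label{e:growth}
\mm(B_s(y))\le C(s/r)^{n-1/4}r^n\qquad\text{for }s\le20r.
\end{equation}
The function $\Phi:=\frac12\bar\sfd(u(y),\cdot)^2$ is smooth, with $P(d\Phi,d\Phi)=2\Phi$ and $D^2\Phi=I+O(r)$. Since $f^2/2=\Phi\circ u$, on $B_{20r}(y)$ we have, for small $r$,
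$$|\Gamma(f)-1|\le C|h|,\qquad\Delta(f^2/2)\le n+\tfrac14+C|h|,\qquad\Gamma(w,f)\le\big(|\nabla f|-|\nabla f|^2\big)_+\le C|h|.$$

Let $q:=n+\frac12$, and for $0<s<r$ let $\eta(t):=(\max\{t,s\}^{-q}-(5r)^{-q})_+$. The function $w\,\eta(f)$ has compact support in $B_{20r}(y)$. Integrating by parts,
$$0=\int_{B_{20r}(y)}\Big(w\,\eta(f)\Delta(f^2/2)+f\eta(f)\Gamma(w,f)+wf\eta'(f)\Gamma(f)\Big).$$
On $\{s<f<5r\}$ the integrand is at most $-\frac14wf^{-q}+Cf^{1-q}|h|$. On $\{f\le s\}$ it is at most $Cs^{1-q}$, so by \eqref{e:growth} this set contributes at most $O(s^{1/4})$. Letting $s\downarrow0$, we get $\int_{\{f<5r\}}wf^{-q}\le C\int_{\{f<5r\}}f^{1-q}|h|$. Hence
\begin{equation}\label{e:riesz}
\fint_{B_r(x)}w_y\le Cr^{1/2}\int_{B_{11r}(x)}\frac{|h(z)|}{\sfd(y,z)^{n-1/2}}\,d\mm(z).
\end{equation}

For $y=x$, summing \eqref{e:h} over dyadic annuli shows that the right side is $o(r^3)$. For the double mean, note that \eqref{e:growth} implies $\mm(S\cap B_s(z))\le C(s/r)^{n-1/4}r^n$ for all $z$ and $s$. Thus $\int_S\sfd(y,z)^{1/2-n}\,d\mm(y)\le Cr^{1/2}$. The integral of \eqref{e:riesz} over $y\in S$ is therefore at most $Cr\int_{B_{11r}(x)}|h|=o(r^{n+3})$.
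\end{proof}

\subsection{The uniform upper bound on noncollapsed spaces}

\begin{proposition}\label{p:uniform}
Suppose that $X$ is noncollapsed and that $V$, $DV$ and $D^2V$ vanish at $u(x)$. Then $\sfd(y,z)\le\bar\sfd(u(y),u(z))+o(r^3)$ uniformly for $y,z\in B_r(x)$.
\end{proposition}

\begin{proof}
By assumption, $\Theta_x$ is the Taylor polynomial of $(\det P)^{-1/2}$. So \eqref{e:theta} gives $\dv(P/\sqrt{\det P})=O(|a|^2)$.

Multiply $\sfd$, $\bar\sfd$ and $u$ by $1/r$, multiply $\mm$ by $r^{-n}$, and replace $P(a)$ by $P(ra)$, keeping the same letters. We must now prove the inequality on $B_1(x)$, with error $o(r^2)$. On any fixed bounded set, balls of radius $t$ have measure comparable to $t^n$. On such a set, \eqref{e:h} and Proposition \ref{p:lower} give for small $r$
\begin{equation}\label{e:scaled}
\begin{gathered}
|P-I|+|DP|\le Cr,\qquad|\dv(P/\sqrt{\det P})|\le Cr^3,\\
\int|h|=o(r^2),\qquad h\ge-r^2I,\qquad T:=-\Delta^\star h+\Lambda r^2I\,\mm\ge0.
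\end{gathered}
\end{equation}
By (P7) we may use $u$ to regard $G$, $h$ and the measure $T$ as defined on a large ball of $\R^n$, where $\LL^n=\sqrt{\det G}\,\nu$. Let $\Delta_0$ be the euclidean Laplacian. For a matrix $M$ write $\widehat M:=M-\frac12(\tr M)I$, and put
$$\EE:=|h|^2+r|h|+r^3.$$

\medskip
CLAIM 1: \emph{for smooth functions $\varphi$ and vector fields $Y$ supported in $\BB_{30}$,}
\begin{align}
\int\varphi\,dT&=-\int h\,\Delta_0\varphi\,d\nu+\Lambda r^2I\int\varphi\,d\nu+O\Big(\int\EE|D^2\varphi|\,d\nu\Big),\label{e:poisson}\\
\int DY:d\widehat T&=O\Big(\int\EE\,(|DY|+|D^2Y|+|D^3Y|)\,d\nu\Big).\label{e:bianchi}
\end{align}
The first formula follows from $\Delta(\varphi\circ u)=G^{ij}\partial_{ij}\varphi(u)$ and $|h||G-I|\le C\EE$. For the second, Taylor expansion gives
$$G-\sqrt{\det G}\,\frac P{\sqrt{\det P}}=P-h-P\sqrt{\det(I-P^{-1}h)}=-\widehat h+O(\EE).$$
Integrate this against $DY\,d\nu$. The first term on the left gives $0$, by \eqref{e:gauge}. The second becomes a Lebesgue integral, and by \eqref{e:scaled} it gives $O(r^3\int|Y|\,da)$. Since $\LL^n\le C\nu$, we obtain
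$$\int\widehat h:DY\,d\nu=O\Big(\int\EE(|Y|+|DY|)\,d\nu\Big).$$
Apply this to $\Delta_0Y$, and apply \eqref{e:poisson} to the entries of $DY$. The only term left is a multiple of $r^2\int\dv Y\,d\nu=r^2\int(I-G):DY\,d\nu$, which is $O(\int\EE|DY|\,d\nu)$. This proves the claim.

\medskip
Fix a radial $\zeta\in C_c^\infty(\BB_1)$, with $\zeta\ge0$ and $\int\zeta=1$, which is a positive constant on $\BB_{1/2}$. Let $\phi(a):=\int_{|a|}^\infty\tau\zeta(\tau)\,d\tau$. The kernels $\zeta_t:=t^{-n}\zeta(\cdot/t)$ and $\phi_t:=t^{-n}\phi(\cdot/t)$ satisfy
$$\nabla\phi_t(a)=-t^{-2}\zeta_t(a)\,a,\qquad\partial_t\zeta_t=t\Delta_0\phi_t.$$
For $b\in\BB_{20}$ and $t\le1$ define
$$h_t:=\zeta_t*(h\nu),\qquad T_t:=\phi_t*T,\qquad e_t(b):=t^{-n}\int_{\BB_t(b)}\EE\,d\nu.$$

\medskip
CLAIM 2: \emph{there are smooth functions $Z_t(b,v)$, with $|Z_t|+|\nabla_vZ_t|\le Ct^2\tr T_t$ for $|v|\le1$, such that for $|v|\in\{0,1\}$}
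\begin{align}
\partial_th_t&=-tT_t+O\big(r^2t^{1-n}\nu(\BB_t(b))+e_t/t\big),\label{e:flow}\\
2t\,T_t(v,v)&\le\partial_t(t^2\tr T_t)-v\cdot\nabla_bZ_t+Ce_t/t.\label{e:mono}
\end{align}
Formula \eqref{e:flow} is \eqref{e:poisson} with $\varphi=\phi_t(\cdot-b)$. The proof of \eqref{e:mono} follows that of the monotonicity formula for stationary varifolds \cite{All}. Write $\xi:=a-b$ and $\xi^\perp:=\xi-(\xi\cdot v)v$, and take $Y(a):=\phi_t(\xi)\xi^\perp$. Since $T(\xi^\perp,\xi^\perp)\ge0$, we have
\begin{align*}
DY:T&\le\phi_t\,\big(\tr T-T(v,v)\big)+T\big(v,\partial_v(\phi_t\xi^\perp)\big),\\
\dv Y&=-t\partial_t\phi_t-\partial_v\big(\phi_t\,\xi\cdot v\big).
\end{align*}
Here $\partial_v:=v\cdot\nabla_a=-v\cdot\nabla_b$. The right side of \eqref{e:bianchi} is $O(e_t/t^2)$. Multiplying by $2t$, we obtain \eqref{e:mono} with
$$Z_t(b,v):=t\int\phi_t(\xi)\,\big(2\,dT(v,\xi^\perp)+(\xi\cdot v)\,d\tr T\big).$$
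The bounds on $Z_t$ follow from $T\ge0$ and $|\xi|\le t$.

\medskip
CLAIM 3: \emph{let $\kappa:=(p-1)/2$. For small $r$, all $y\in B_{10}(x)$ and all $t\in[r^3,1]$,}
\begin{equation}\label{e:morrey}
\fint_{B_t(y)}|h|\le r^{2-\kappa},\qquad\BB_t(u(y))\subset u(B_{2t}(y)),\qquad\fint_{B_{3t}(y)}\EE\le Cr^{2+\kappa}.
\end{equation}
By \eqref{e:scaled}, the first bound holds for $t$ between $1/4$ and any fixed constant. Suppose that it holds down to some scale $s\ge r^3$, and let $t\in[s,1]$ and $b:=u(y)$. All constants below are independent of $s$.

Lemma \ref{l:split} applies at $y$ at all scales in $[s,100]$. Every point of $\BB_t(b)$ has its preimage in $B_{42}(x)$, so the inclusion in \eqref{e:morrey} follows. By (P2) and the boundedness of $h$,
$$\fint_{B_{3t}(y)}|h|^2\le C\fint_{B_{3t}(y)}|h|^p\le Cr^{p(2-\kappa)}.$$
Both $p(2-\kappa)$ and $3-\kappa$ are at least $2+\kappa$, so the third bound in \eqref{e:morrey} holds. In particular
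\begin{equation}\label{e:err}
e_t(b)\le Cr^{2+\kappa},\qquad\nu(\BB_t(b))\le Ct^n.
\end{equation}

At scale $1$ we have $|h_1|+\tr T_1\le Cr^2$. Integrating \eqref{e:mono} with $v=0$ gives $t^2\tr T_t(b)\le Cr^2$. Integrating \eqref{e:flow} then gives $|h_t(b)|\le Cr^2|\log r|$. Now $|h|\le\tr h+2nr^2$ by \eqref{e:scaled}, and $u(B_{t/4}(y))\subset\BB_{t/2}(b)$ by Proposition \ref{p:lower}. Hence
$$\fint_{B_{t/4}(y)}|h|\le Cr^2|\log r|\le r^{2-\kappa}.$$
So the first bound holds down to the scale $s/4$, and the claim follows by induction.

\medskip
From now on $s:=r^3$. Note that \eqref{e:err} holds for all $b\in\BB_3\subset u(B_6(x))$ and $t\in[s,1]$.

\medskip
CLAIM 4: \emph{let $\gamma$ be a curve in $\BB_3$ with $|\dot\gamma|=1$, with $|\ddot\gamma|\le C$, and of length at most $C$. Then $\int_\gamma h_s(\dot\gamma,\dot\gamma)\le o(r^2)$, uniformly in $\gamma$.}

Fix $\sigma\in(0,1)$. By \eqref{e:scaled} and \eqref{e:poisson}, $|h_\sigma|=o(r^2)$ and $\sigma^2\tr T_\sigma\le C\sigma^2r^2+o(r^2)$. By \eqref{e:mono} with $v=0$, the latter bound also holds for $t^2\tr T_t$ when $t\in[s,\sigma]$. It therefore holds for $|Z_t|+|\nabla_vZ_t|$ as well. Since $\dot\gamma\cdot\nabla_bZ_t=(Z_t(\gamma,\dot\gamma))'-\ddot\gamma\cdot\nabla_vZ_t$, we get
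$$\Big|\int_\gamma\dot\gamma\cdot\nabla_bZ_t(\gamma,\dot\gamma)\Big|\le C\sigma^2r^2+o(r^2).$$
Now integrate \eqref{e:flow} and \eqref{e:mono}, with $v=\dot\gamma$, along $\gamma$ and over $t\in[s,\sigma]$. Using $T_s\geq0$, we find
$$\int_\gamma h_s(\dot\gamma,\dot\gamma)\le\int_s^\sigma\!\!\int_\gamma t\,T_t(\dot\gamma,\dot\gamma)\,dt+C\sigma^2r^2+o(r^2)\le C\sigma^2r^2+o(r^2).$$
The constant $C$ does not depend on $\sigma$, so the claim follows.

\medskip
CONCLUSION. Let $S$ be the set of $y'\in B_{10}(x)$ with $\fint_{B_t(y')}|h|\le\delta/2$ for all $t\le s$. By \eqref{e:morrey} and Lemma \ref{l:split}, $u^{-1}$ is $2$-Lipschitz on $u(S)$. The maximal inequality for $|h|^2$ and \eqref{e:morrey} give $\mm(B_{2s}(y')\setminus S)\le Cr^{2+\kappa}s^n$ for all $y'\in B_6(x)$. Hence $S$ meets each of these balls, and
\begin{equation}\label{e:miss}
\LL^n(\BB_s(b)\setminus u(S))\le Cr^{2+\kappa}s^n\qquad\text{for }b\in\BB_3.
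\end{equation}

Fix $y,z\in B_1(x)$. Let $F$ be a $2$-Lipschitz function on $\R^n$ with $F\circ u=\sfd(y,\cdot)$ on $S$. Then $F_s:=\zeta_s*F$ satisfies
$$\sfd(y,z)\le F_s(u(z))-F_s(u(y))+Cs.$$
Outside sets of arbitrarily small measure, $F$ agrees with $C^1$ functions. The chain rule and the locality of the gradient therefore give $G(dF,dF)\le1$ a.e. on $u(S)$. On that set $|h|\le\delta/2$ a.e., so for a unit vector $v$
$$\partial_vF\le\sqrt{G^{-1}(v,v)}\le|v|_{\bar g}+\tfrac12h(v,v)+C\EE\qquad\text{a.e. on }u(S).$$
Convolve with $\zeta_s$, using \eqref{e:err}, \eqref{e:miss} and $\LL^n=(1+O(|h|+r))\nu$. We obtain
$$\partial_vF_s\le|v|_{\bar g}+\tfrac12h_s(v,v)+o(r^2)\qquad\text{on }\BB_3.$$
Integrate this along the minimizing $\bar g$-geodesic from $u(y)$ to $u(z)$, parametrized by euclidean arclength. By \eqref{e:scaled} this curve satisfies the hypotheses of Claim 4. Thus $\sfd(y,z)\le\bar\sfd(u(y),u(z))+o(r^2)$.
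\end{proof}

\section{Proof of the main results}\label{s:main}

\subsection{Second-order rectifiability}

\begin{proof}[Proof of Theorem \ref{t:main}]
Take the charts of Lemma \ref{l:charts}, subdivided as in Section \ref{s:metric}, and define $g$ and $V$ by \eqref{e:gV}. Statement (1) is contained in \eqref{e:onE}. Statement (2) follows from \eqref{e:gbar} and Propositions \ref{p:lower} and \ref{p:mean}. Statement (4) follows from Theorem \ref{t:jets} and Proposition \ref{p:whitney}.

If $X$ is noncollapsed, then \eqref{e:onE} and the area formula give $V=0$ a.e. on $u(E)$. Hence $DV$ and $D^2V$ also vanish a.e. on $u(E)$. Discard the exceptional points and exhaust the rest of $E$ by compact sets. Statement (3) now follows from \eqref{e:gbar} and Propositions \ref{p:lower} and \ref{p:uniform}.
\end{proof}

\subsection{$\mm$-a.e. existence of the curvature tensor}

In the next statement the maps need not be harmonic.

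\begin{proposition}[The distance determines the curvature]\label{p:unique}
Let $u,u':X\to\R^n$ be Lipschitz maps which are biLipschitz on a Borel set $E$. Let $g,g'$ be $C^2$ metrics such that both $(u,g)$ and $(u',g')$ satisfy \eqref{e:main} a.e. on $E$. Then for a.e. $x\in E$, the differential $A$ of $u'\circ(u|_E)^{-1}$ at $u(x)$ is an isometry from $g$ to $g'$, and it carries $\Rm_g(u(x))$ to $\Rm_{g'}(u'(x))$.
\end{proposition}

\begin{proof}
By (P5) we may assume that $\mm$ is comparable to $\HH^n$ on $E$, that $x$ is regular, and that $u(x)$ is a density point of $u(E)$ at which $A$ exists. As in \eqref{e:gbar}, we may replace $g$ and $g'$ by their second Taylor polynomials. Put $\xi:=\exp_{u(x)}^{-1}\circ u$, and recall that
$$\sfd_g(\exp Y,\exp Z)^2=|Y-Z|^2-\tfrac13\Rm_g(Y,Z,Z,Y)+O(|Y|^5+|Z|^5).$$

Fix vectors $Y_0,\dots,Y_n,Z_0,\dots,Z_n$. For $\eta>0$ and small $r$, the set $\{y\in E:|\xi(y)-rY_i|<\eta r\}$ has measure at least $c\eta^nr^n$, and likewise for $Z_j$. Choose one point at random in each of these sets, apply Chebyshev's inequality to \eqref{e:main}, and let $\eta\to0$ slowly with $r$. This gives points $y_i,z_j\in E$ with
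$$\xi(y_i)=rY_i+o(r),\qquad\xi(z_j)=rZ_j+o(r),$$
such that, for both charts, $D=o(r^3)$ on all the pairs $(x,y_i)$, $(x,z_j)$ and $(y_i,z_j)$. Consequently
\begin{align*}
M_{ij}&:=\tfrac12\big(\sfd(x,y_i)^2+\sfd(x,z_j)^2-\sfd(y_i,z_j)^2\big)\\
&\phantom{:}=\langle\xi(y_i),\xi(z_j)\rangle+\tfrac16r^4\Rm_g(Y_i,Z_j,Z_j,Y_i)+o(r^4).
\end{align*}
The same holds in the second chart, with the vectors $AY_i$ and $AZ_j$. Comparing the limits of $r^{-2}M_{ij}$ shows that $A$ is an isometry.

For $n\ge2$, let $(Y_i)_{i\ge1}$ and $(Z_j)_{j\ge1}$ be equally oriented orthonormal bases, and let $Y_0=-Y_1$ and $Z_0=-Z_1$. The $(n+1)\times(n+1)$ matrix $\langle\xi(y_i),\xi(z_j)\rangle$ is singular. The cofactors of $\langle Y_i,Z_j\rangle$ equal $1$ for $i,j\in\{0,1\}$, and vanish otherwise. Therefore
$$\lim_{r\downarrow0}r^{-2n-4}\det M=\tfrac23\Rm_g(Y_1,Z_1,Z_1,Y_1).$$
The same limit equals $\frac23\Rm_{g'}(AY_1,AZ_1,AZ_1,AY_1)$. So the sectional curvatures agree, and they determine the tensor.
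\end{proof}

\begin{proof}[Proof of Corollary \ref{c:curv}]
It remains to prove \eqref{e:BE} and \eqref{e:vol}. Let $L:=\Delta_g-g(\nabla V,\nabla\,\cdot)$. By \eqref{e:onE}, $\Delta(\Phi\circ u)=(L\Phi)\circ u$ a.e. on $E$ for every $\Phi\in C^2$.

Let $F$ be a polynomial of degree at most two with $F(0)=0$. Put $f:=F\circ u\in\Test$ and $\Phi:=|dF|_g^2\in C^2$. The function $\Gamma(f)-\Phi\circ u$ vanishes on $E$. By Lemma \ref{l:flat}, the absolutely continuous part of $\Delta^\star\Gamma(f)$ has density $(L\Phi)\circ u$ on $E$. Since $LF\in C^1$, locality also gives $\Gamma(f,\Delta f)=g(\nabla F,\nabla LF)\circ u$ a.e. on $E$. Thus \eqref{e:bochner} and the classical Bochner formula yield
$$|\Hess_gF|^2+(\Ric_g+\Hess_gV-Kg)(\nabla F,\nabla F)\ge\tfrac1N(LF)^2\qquad\text{a.e. on }u(E).$$
By a density argument the exceptional set can be chosen independently of $F$. At any other point, take $\nabla F=v$ and $\Hess_gF=tg/n$. Then for all $t\in\R$
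$$(\Ric_g+\Hess_gV-Kg)(v,v)\ge\frac{(t-dV(v))^2}N-\frac{t^2}n.$$
If $N>n$, the supremum of the right side is $dV(v)^2/(N-n)$. If $N=n$, it is finite only when $dV(v)=0$. This proves \eqref{e:BE}.

Let $X$ be noncollapsed, and use the notation of Section \ref{s:dist}. By (P7) and Theorem \ref{t:main}(3), $u(B_r(x))$ lies between the $\bar g$-balls with center $0$ and radii $r\pm o(r^3)$. By the area formula,
$$\vol_{\bar g}\big(u(B_r(x))\big)=\int_{B_r(x)}\sqrt{\det(I-P(u)^{-1}h)}=\HH^n(B_r(x))+o(r^{n+2}).$$
So \eqref{e:vol} follows from the corresponding expansion for the smooth metric $\bar g$.
\end{proof}

\subsection{Rate of convergence to the tangent cone}

\begin{proof}[Proof of Corollary \ref{c:rate}]
Let $x\in E$ and normalize at $x$. The $\bar g$-ball of radius $r$ is $O(r^3)$-close to $\BB_r$. As both $X$ and $\bar g$ are geodesic, it suffices to bound the distortion of $u$ on $B_r(x)$ and the size of the balls near $0$ omitted by $u(U)$. In the noncollapsed case this is done by Theorem \ref{t:main}(3) and (P7).

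In general, let $\eta r$ be the supremum of $D$ on $B_r(x)\times B_r(x)$. Since $D$ is Lipschitz, it is at least $\eta r/2$ on a product of two balls of radius $c\eta r$. By (P1) and \eqref{e:main}, $\eta^{2N+1}=o(r^2)$. Next suppose that $u(U)$ omits a ball of radius $\eta'r$ contained in $\BB_{3r}$. Testing \eqref{e:theta} with a bump function on that ball gives $(\eta')^{n+1}=o(r^2)$. Since $n\le N$, both $\eta$ and $\eta'$ are $o(r^{2/(2N+1)})$.
\end{proof}

\section*{Appendix: sharpness of the main theorem}

\subsection*{The metric cannot be taken of class $C^{2,\alpha}$}

On $\R/\mathbb Z$ let $k(t):=\sum_{j\ge1}4^{-j}\sin(2\pi4^{j^2}t)$, and choose a positive periodic function $f$ with $f''=k$. The metric $dt^2+f(t)^2ds^2$ on the torus is a $C^2$-limit of smooth metrics. It therefore defines a noncollapsed $\RCD(K,2)$-space for some $K$, and its Gauss curvature is $-k/f$.

Suppose that \eqref{e:main} held on a set of positive measure with $g\in C^{2,\alpha}$. By Proposition \ref{p:unique} and Fubini's theorem, $k$ would be H\"older continuous on a set $A\subset\R/\mathbb Z$ of positive measure. Near a density point of $A$, for large $j$, there are $t,t'\in A$ with $|t-t'|\le4^{-j^2}$ at which the $j$-th sine is above $1/2$ and below $-1/2$ respectively. The later terms of the series change $k(t)-k(t')$ by at most $\frac23\,4^{-j}$, and the earlier ones by $O(4^{-2j})$. So $k(t)-k(t')\ge4^{-j-1}$ for large $j$, which contradicts H\"older continuity.

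\subsection*{The uniform estimate fails on collapsed spaces}

Let $v$ be a smooth function on $\R^4/\mathbb Z^4$ with $1\le v\le2$ and $\Delta_0v\le1$. Put $w:=\frac16\log v$, and consider the metric $g=e^{2w}I$ with the measure $e^{2w}\LL^4$, so that $V=2w$. This is a time change of the flat torus, cf. \cite{HS}. The formulas for a conformal change give
$$\Ric_g+\Hess_gV-dV\otimes dV=-(\Delta_0w)I-6\,dw\otimes dw\ge-\frac{\Delta_0v}{6v}\,I\ge-g.$$
So the space is $\RCD(-1,5)$. By stability the same is true for a uniform limit of such functions $v$. The limit space is biLipschitz to the torus, so its essential dimension is $4$.

Fix $\chi\in C_c^\infty(\BB_{1/8})$ with $0\le\chi\le1$ and $\chi=1$ near $0$. For $1/\ell\in\mathbb N$, let $\beta_\ell$ be the $\ell\mathbb Z^4$-periodic extension of
$$\chi(a/\ell)\,\frac{\ell^4}{\ell^4+|a|^2}.$$
The fraction is superharmonic on $\R^4$, so $\Delta_0\beta_\ell\le C$ uniformly in $\ell$. Let $v_j:=1+\sum_{i\le j}\epsilon_i\beta_{\ell_i}$, and let $\sfd_j$ be the corresponding distance. We take $\epsilon_1$ small, then inductively $\ell_j$ very small in terms of $\epsilon_j$ and $v_{j-1}$, and $0<\epsilon_{j+1}\le\min\{\epsilon_j/2,\ell_j^2\}$. The limit is an $\RCD(-1,5)$-space whose distance satisfies $\sfd=(1+O(\ell_j^2))\sfd_j$.

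Write $\ell=\ell_j$. Let $o\in\ell\mathbb Z^4$, and let $z_0,\dots,z_4$ be the vertices of a regular simplex with center $o$ and circumradius $\ell/4$. Its edges stay at distance more than $\ell/7$ from the lattice. So the nearly straight $\sfd_{j-1}$-geodesics between vertices avoid the support of $\beta_\ell$, and $\sfd_j=\sfd_{j-1}$ on the vertices. On the other hand $\beta_\ell\ge1/2$ on $\BB_{\ell^2}(o)$, and $\int_0^\infty\ell^4(\ell^4+t^2)^{-1}dt=\pi\ell^2/2$. Hence
$$c\epsilon_j\ell^2\le\sfd_j(o,z_i)-\sfd_{j-1}(o,z_i)\le C\ell^2.$$

Let $\xi_i$ be the normal coordinates of $z_i$ at $o$ for the smooth metric of $v_{j-1}$. At this scale these coordinates distort $\sfd_{j-1}$ by at most $C_{j-1}\ell^3$. Suppose that the six points, with the distance $\sfd$, could be mapped to $\R^4$ with distortion at most $\ell^{5/2}$. After a rigid motion, $z_i$ goes to $\xi_i+O(\ell^{5/2})$. The image $o'$ of $o$ then satisfies
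$$c\epsilon_j\ell^3\le|o'|^2-2\,o'\cdot\xi_i\le C\ell^3\qquad\text{for }i=0,\dots,4.$$
Taking differences gives $|o'|\le C\ell^2$. Since $0$ is a convex combination of the $\xi_i$, we also get $|o'|^2\ge c\epsilon_j\ell^3$. These bounds are incompatible when $\ell\ll\epsilon_j$.

Every ball of radius $4\ell_j$ contains such a configuration. Thus $\limsup_{r\downarrow0}r^{-5/2}\sfd_{GH}(B_r(x),\BB_r)>0$ at every point $x$, and the conclusion of Theorem \ref{t:main}(3) holds nowhere.

\end{document}
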